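# The Caffarelli–Gidas–Spruck theorem for conformal Laplacians of every real order

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every real $\gamma\in(1,n/2)$ we classify the positive singular solutions of $u=(-\Delta)^{-\gamma}u^{(n+2\gamma)/(n-2\gamma)}$ on $\mathbb R^n\setminus\{0\}$. Up to dilation they form a one-parameter family of periodic (Delaunay) solutions, determined by the necksize. We also prove that every non-removable isolated singularity is asymptotic to one of them. Together with the known results for $\gamma\le1$, this settles the classification for all $n\ge2$ and $0<\gamma<n/2$. The main new tool is a strong maximum principle for oscillating solutions of the linearized equation.

## 1. Introduction

González, Mazzeo and Sire [GMS] posed the fractional singular Yamabe problem: describe the complete conformal metrics of constant positive $Q_\gamma$-curvature on the complement of a closed set, for $0<\gamma<n/2$. The basic case is the twice punctured sphere, which should model every isolated singularity. Put
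$$a=\tfrac n2-\gamma,\qquad b=\tfrac n2+\gamma,\qquad p=b/a,$$
and let $\mathcal I=(-\Delta)^{-\gamma}$ be convolution with $c_{n,\gamma}|x|^{-2a}$. After stereographic projection, a distributional solution of $P_\gamma u=u^p$ on $S^n$, regular away from the poles, becomes a solution of
$$u=\mathcal I(u^p),\qquad 0<u\in C(\mathbb R^n\setminus\{0\}).\tag{1.1}$$

If $u$ is bounded near $0$, it is a standard bubble $c\,(\mu/(\mu^2+|x-x_0|^2))^a$ [CLO2, Li]. Otherwise we call it *singular*, and it is radial [CLO1]. With $t=-\log|x|$, the function $v(t)=|x|^au(x)$ then solves a convolution equation
$$v=K*v^p\quad\text{on }\mathbb R.\tag{1.2}$$
Periodic solutions were constructed in [DDGW, JX]. Jin and Xiong [JX] state the classification of all solutions of (1.2) as an open question.

**Previous results.** The classification is known for:

- $\gamma=1$, by Caffarelli, Gidas and Spruck [CGS];
- $\gamma=2$, by Frank and König [FK], and all integers $\gamma$, by König [Kö];
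- $0<\gamma<1$, by Jin, Liao and Xiong [JLX1, JLX2]. See also [ADORW] for $\gamma$ just below $1$, and [B] for $\gamma=\frac12$.

These proofs use either an ODE or a second-order extension problem. To my knowledge, the classification was not known for any non-integer $\gamma>1$.

Let $v_*$ be the positive constant solution of (1.2), and let $B(t)=c(\cosh t)^{-a}$ be the bubble.

**Theorem 1.** *Let $1<\gamma<n/2$.*

*(a) For each $\varepsilon\in(0,v_*]$, equation (1.2) has exactly one solution $v_\varepsilon$ with $v_\varepsilon(0)=\min v_\varepsilon=\varepsilon$. It is constant if $\varepsilon=v_*$. Otherwise it is even and periodic, with least period $2L_\varepsilon$, and $v_\varepsilon'>0$ on $(0,L_\varepsilon)$.*

*(b) The singular solutions of (1.1) are exactly the functions $|x|^{-a}v_\varepsilon(\log|x|+\tau)$, with $0<\varepsilon\le v_*$ and $\tau\in\mathbb R$.*

*(c) $v_\varepsilon$ and $L_\varepsilon$ depend continuously on $\varepsilon$. As $\varepsilon\to0$, $L_\varepsilon\to\infty$ and $v_\varepsilon(\cdot+L_\varepsilon)\to B$ in $C^\infty_{\rm loc}$.*

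**Theorem 2.** *Let $1<\gamma<n/2$, and let $\mathbb B$ be the unit ball. Suppose that $0<u\in C(\mathbb B\setminus\{0\})\cap L^p(\mathbb B)$ satisfies*
$$u=\mathcal I(u^p1_{\mathbb B})+h,\qquad 0<h\in C^1(\mathbb B).\tag{1.3}$$
*Then either $u$ is bounded near $0$, or there are $\varepsilon\in(0,v_*]$, $\tau\in\mathbb R$ and $\eta>0$ such that*
$$u(x)=|x|^{-a}v_\varepsilon(\log|x|+\tau)\,\bigl(1+O(|x|^\eta)\bigr)\qquad(x\to0).$$

Under the hypotheses of Theorem 2, Jin and Xiong [JX, Theorem 1.3] proved
$$u(x)\le C|x|^{-a},\qquad u(x)=\bar u(|x|)\,(1+O(|x|))\qquad(x\to 0),\tag{1.4}$$
where the bar denotes the spherical mean. We use this result. Delaunay asymptotics for $\gamma=2$ are in [AO, R]. Theorem 2 appears to be new also for integers $\gamma\ge3$. For these it applies, by [JX, §2], to positive solutions of $(-\Delta)^\gamma u=u^p$ with $(-\Delta)^ju\ge0$ for $j<\gamma$.

**Method.** For integer $\gamma$, the operator $K*$ is a product of second-order resolvents and does not increase the number of sign changes. This is the basis of [Kö]. For other $\gamma$ there is an additional factor, a *mixture* of resolvents, which can create zeros.

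In §4 we show that, for $\gamma\ge2$, it cannot do so on suitably oscillating differences of solutions. The reason is that the relative height of each nodal interval drops by at most the factor $p$ under the whole product. In §5 we combine this with a sliding argument for phase curves, modelled on Kolmogorov's comparison theorem [Ko]. The range $1<\gamma<2$ is treated in §6 by a multiplier estimate. Theorem 2 is proved in §7.

Throughout, $1<\gamma<n/2$. A *double zero* is a point where a function and its derivative both vanish.

## 2. Preliminaries

### The kernel

In the coordinates $x=e^{-t}\theta$, the operator $|x|^a\mathcal I|x|^{-b}$ has kernel
$$\mathbf K(t-s,\theta,\theta')=c\,(\cosh(t-s)-\theta\cdot\theta')^{-a}.$$
On spherical harmonics of degree $l$ it acts by convolution with an even function $K_l$, and $K=K_0$. The classical formula for Riesz potentials of homogeneous functions gives
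$$\hat K_l(z):=\int K_l(t)e^{-zt}dt=2^{-2\gamma}\,\frac{\Gamma(\frac{a+l+z}2)\Gamma(\frac{a+l-z}2)}{\Gamma(\frac{b+l+z}2)\Gamma(\frac{b+l-z}2)},\qquad|\operatorname{Re}z|<a+l.\tag{2.1}$$
By the Funk–Hecke formula, $K_l(t)=c\int_0^\infty s^{-\gamma}e^{-s\cosh t}I_{l+n/2-1}(s)\,ds$, with $c$ independent of $l$. Modified Bessel functions decrease with their order, so $K_1>K_2>0$.

Set
$$m=\lfloor\gamma\rfloor,\qquad a_j=a+2j,\qquad k=\hat K(0),\qquad\mathcal N=\{a_m,a_{m+1},\dots\}\cup\{\infty\}.$$
The set $\mathcal N$ is compact. Let $G_\mu=(1-\mu^{-2}\partial^2)^{-1}$ be convolution with $\frac\mu2e^{-\mu|t|}$, and let $G_\infty$ be the identity. By the product formula for $\Gamma$,
$$\hat K(z)=k\prod_{j<m}\frac1{1-z^2/a_j^2}\ \prod_{j\ge m}\frac{1-z^2/(a_j+2\gamma-2m)^2}{1-z^2/a_j^2}.$$
In the second product the zeros and poles interlace, or cancel. Each of its partial products is therefore a convex combination of $1$ and the functions $(1-z^2/a_j^2)^{-1}$. Passing to the limit, we obtain a probability measure $\omega$ on $\mathcal N$ such that
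$$K*=k\,G_{a_0}\cdots G_{a_{m-1}}\int_{\mathcal N}G_\nu\,d\omega(\nu)=\sum_{j\ge0}\kappa_jG_{a_j},\qquad\sum|\kappa_j|<\infty.\tag{2.2}$$
The second form follows from the first by partial fractions.

In particular $K\asymp e^{-a|t|}$ and $|K'|\le aK$. So every positive solution of (1.2) satisfies
$$|v'|\le av.\tag{2.3}$$
Hence $v(t)\ge v(t)^p\int K(s)e^{-b|s|}ds$, which bounds $v$ by a universal constant. Since $K'\in L^1$, $v$ is smooth.

Let $\mathcal S$ be the set of solutions of (1.2) with $\inf v>0$. Their derivatives are all bounded, so their translates are precompact in $C^\infty_{\rm loc}$, with limits in $\mathcal S$.

We have $kv_*^{p-1}=1$. Put $V_*=pv_*^{p-1}=p/k$. The function $\xi\mapsto\hat K(i\xi)$ has negative derivative on $(0,\infty)$ and tends to $0$. So there is a unique $\xi_*>0$ with $V_*\hat K(i\xi_*)=1$.

**Lemma 2.1.** *Let $T$ be a nonempty product of operators $G_\mu$ with $\mu<\infty$, or $T=K*$.*

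*(i) Let $\varphi$ be smooth, even, $2L$-periodic, nonconstant and nonincreasing on $[0,L]$. Then $y=T\varphi$ satisfies*
$$y'<0\text{ on }(0,L),\qquad y''(0)<0<y''(L).\tag{2.4}$$

*(ii) Let $\psi=K*(V\psi)$ be bounded, and positive on an open interval $I$. Suppose that $V\psi$ is nonnegative on $\mathbb R$, or is odd, $2L$-periodic and nonnegative on $(0,L)\supset I$. Then $\hat K(i\pi/|I|)\inf_IV\le1$.*

*Proof.* For (i), apply the maximum principle and Hopf's lemma to $y'$ on $(0,L)$, one factor at a time.

For (ii), let $e>0$ be the first Dirichlet eigenfunction of $I$. Each $G_\mu$ preserves both sign conditions. If $\varphi$ satisfies one of them, integration by parts gives
$$\int_Ie\,\varphi\le\bigl(1+\pi^2\mu^{-2}|I|^{-2}\bigr)\int_Ie\,G_\mu\varphi.$$
By (2.2), $\int_Ie\psi\ge\hat K(i\pi/|I|)\int_IeV\psi$. ∎

### The Hamiltonian

The following is an integral form of the usual Pohozaev invariant and Wronskian. Define
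$$J(f,g)=-\tfrac12\iint_{x<0<y}K'(y-x)\,[f(x)g(y)+g(x)f(y)]\,dx\,dy,$$
$$\Omega_t(g,f)=\iint_{x<t<y}K(y-x)\,[g(x)f(y)-f(x)g(y)]\,dx\,dy,$$
$$\mathcal H(v)=J(v^p,v^p)-\frac{v(0)^{p+1}}{p+1}.$$
For functions of polynomial growth, integration by parts and differentiation give
$$2J(f,g)=f(0)\,(K*g)(0)+\Omega_0(g,f'),\qquad\tfrac d{dt}\Omega_t(g,f)=g\,K*f-f\,K*g.\tag{2.5}$$
Let $v>0$ be bounded with bounded derivative, and put $f=v^p$ and $r=v-K*f$. Then (2.5) gives
$$\tfrac d{dt}\bigl[\mathcal H(v(\cdot+t))+f(t)r(t)\bigr]=f'(t)r(t).\tag{2.6}$$
Thus $\mathcal H$ is translation invariant on solutions. It is continuous under bounded, locally uniform convergence.

**Lemma 2.2.** *Under the hypotheses of Theorem 2, either $u$ is bounded near $0$ or $\liminf_{x\to0}|x|^au(x)>0$.*

*Proof.* This is a Pohozaev argument as in [KMPS]; compare [JX]. Absorb the contribution of an outer annulus into $h$ and rescale. We may then assume that $v=|x|^au$ satisfies $v=\mathbf Kf+e^{-at}h$ for $t>0$, with $f=v^p1_{t>0}$ bounded. Put
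$$A_-(t)=\int_{-\infty}^te^{a(s-t)}\bar f\,ds,\qquad A_+(t)=\int_t^\infty e^{a(t-s)}\bar f\,ds,\qquad X=A_-+A_+.$$
Then $X'=a(A_+-A_-)$ and $X''=a^2X-2a\bar f$. By (1.4), $v\asymp X$ for large $t$. Suppose that $\liminf_{t\to\infty}X=0$, and set
$$\mathcal P(t)=-\iint_{x<t<y}\iint\mathbf K'(y-x,\theta,\theta')f(x,\theta)f(y,\theta')-\frac1{p+1}\int v(t,\theta)^{p+1}d\theta .$$
Then $\mathcal P'=\int f\,\partial_t(\mathbf Kf-v)\,d\theta=O(e^{-at}\bar f)$. Since $|X'|\le aX$, we have $\mathcal P\to0$ along any sequence $t\to\infty$ on which $X\to0$. Hence $|\mathcal P|\le Ce^{-at}A_+$.

We have $-\mathbf K'(s)\ge0$ for $s>0$, and $-\mathbf K'(s)\ge ce^{-as}$ for $s\ge1$. So the first term of $\mathcal P$ is at least $c(A_--CX^p)A_+$. At a large critical point of $X$ we have $A_\pm=X/2$, and therefore $X\le CX^p+Ce^{-at}$.

If $X\to0$ along a sequence of critical points tending to $\infty$, then $e^{at}A_-$ is bounded along it, so $\int e^{as}\bar f<\infty$. Otherwise $X\to0$ as $t\to\infty$. The equation $X''=(a^2-o(1))X$ then gives $X=O(e^{-a't})$ for every $a'<a$, and again $\int e^{as}\bar f<\infty$. In both cases $X=O(e^{-at})$, so $u$ is bounded. ∎

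Apply Lemma 2.2 to a radial solution of (1.1) and to its Kelvin transform. It follows that **every positive solution of (1.2) is a translate of $B$ or belongs to $\mathcal S$.** So we must classify $\mathcal S$.

## 3. A continuum of periodic solutions

A *normalized wave* is an even, $2L$-periodic element of $\mathcal S$ satisfying (2.4). A *wave* is a translate of one. Evaluating (1.2) at the extrema of a nonconstant periodic solution shows that $\min v<v_*<\max v$.

We identify an even $2L$-periodic solution with the pair $(L,v(L\,\cdot))\in(0,\infty)\times C_{\rm even}(\mathbb R/2\mathbb Z)$. On positive solutions, convergence in this space implies smooth convergence. Put $L_*=\pi/\xi_*$.

**Proposition 3.1.** *There is a closed connected set $\mathcal F$, consisting of $(L_*,v_*)$ and of waves, on which $L$ is unbounded. The sets $\mathcal F\cap\{L\le C\}$ are compact. Normalized waves with $L\to\infty$ converge to $B$ in $C^\infty_{\rm loc}$. In particular, $\min v$ takes every value in $(0,v_*]$ on $\mathcal F$.*

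*Proof.* The rescaled map $v\mapsto K*v_+^p$ is compact. Its linearization at $v_*$ has the simple eigenvalues $V_*\hat K(i\pi j/L)$, $j\ge0$. For $j\ge1$ they cross $1$ exactly at $L=jL_*$.

Let $\mathcal F$ be the component of $(L_*,v_*)$ in the closure of the nonconstant solutions. The zero solution is isolated and plays no role. By Rabinowitz's global bifurcation theorem [Ra; Ki, §II.3], $\mathcal F$ is noncompact or contains $(jL_*,v_*)$ for some $j\ge2$.

By Lemma 2.1(i), monotonicity on $[0,L]$ is an open and closed condition among nonconstant solutions. Near $(jL_*,v_*)$, the normalized difference $v-v_*$ is $C^2$-close to $\pm\cos(j\pi t/L)$. So these solutions are monotone on $[0,L]$ exactly when $j=1$. Hence $\mathcal F\setminus\{(L_*,v_*)\}$ consists of waves, and $\mathcal F$ is noncompact.

Solutions are uniformly bounded. The inequality $\|v'\|_2\le C\hat K(i\pi/L)\|v'\|_2$, taken over a period, bounds $L$ from below. So $\mathcal F\cap\{L\le C\}$ is compact and $L$ is unbounded.

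A limit of normalized waves with $L\to\infty$ is an even positive solution, nonincreasing on $(0,\infty)$. Its limit at infinity is $0$ or $v_*$. In the second case, Lemma 2.1(ii) with $\psi=-v'$ gives in the limit $V_*\hat K(i\pi/|I|)\le1$ for arbitrarily long intervals $I$. This contradicts $V_*k=p>1$. So the limit is $B$. ∎

## 4. A strong maximum principle for alternating functions

In this section and the next, $\gamma\ge2$, so $m\ge2$. Put $\Lambda=\{a_0,\dots,a_{m-1}\}$.

A *level* is a subset $S\subset\Lambda\cup\{\nu\}$, for some $\nu\in\mathcal N$. We write $\varphi_S=\prod_{\mu\in S}G_\mu\varphi$ and omit braces around single elements. Since $G_\infty$ is the identity, we identify $S\cup\infty$ with $S$. The levels then form a compact set, and
$$K*\varphi=k\int\varphi_{\Lambda\cup\nu}\,d\omega(\nu).$$
We will use the resolvent identity
$$(\nu^2-a^2)\,G_\nu G_a=\nu^2G_a-a^2G_\nu.\tag{4.1}$$
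The next lemma says that its first term dominates the second by more than the factor $p$.

**Lemma 4.1.** *Let $\varrho>0$ be bounded with $|\varrho'|\le b\varrho$, and let $\nu\in\mathcal N$ be finite. Then $p\,a^2G_\nu\varrho<\nu^2G_a\varrho$.*

*Proof.* The kernel of $pa^2G_\nu-\nu^2G_a$ is a positive multiple of $\Phi(|s|)$, where $\Phi(s)=be^{-\nu s}-\nu e^{-as}$. If $\nu\ge b$, then $\Phi<0$ for $s>0$.

Otherwise $\Phi$ changes sign once, from $+$ to $-$, at some $s_0>0$. Since $\varrho(t\pm s)e^{bs}$ is nondecreasing in $s$,
$$\int_0^\infty\Phi(s)\varrho(t\pm s)\,ds\le\varrho(t\pm s_0)e^{bs_0}\Bigl(\frac b{\nu+b}-\frac\nu{a+b}\Bigr).$$
The bracket is negative exactly when $b(a+b-\nu)<\nu^2$. This holds because $b<\nu+2$ and $a+b-\nu<a+2\le\nu-2$. ∎

Call $\varphi$ *$L$-alternating* if there are points $z_j=z_j(\varphi)\in[(j-1)L,jL]$ such that $(-1)^j\varphi\ge0$ on $[z_j,z_{j+1}]$ for all $j\in\mathbb Z$. This property is closed under locally uniform limits. It implies $(-1)^j\varphi(jL)\ge0$. On
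$$I_j=[(j-1)L,(j+1)L],$$
the function $(-1)^j\varphi$ has the weak sign pattern $-,+,-$.

**Theorem 4.2.** *Let $V,F$ be smooth, bounded and positive, with*
$$|F'|\le bF,\qquad V\cdot(K*F)\le pF.\tag{4.2}$$
*Let $g\not\equiv0$ be a smooth function of polynomial growth with $g=V\cdot(K*g)$. If every $g_S$ is $L$-alternating, then no $g_S$ has a double zero.*

*Proof.* **Step 1: heights.** Put
$$M_j(S)=\max_{I_j}\,(-1)^jg_S/F_S\ge0,\qquad M_j=M_j(\Lambda).$$
The function $M_j(S)F_{S\cup\mu}-(-1)^jg_{S\cup\mu}$ is a supersolution of $1-\mu^{-2}\partial^2$ on $I_j$, and it is nonnegative at the endpoints. Hence $M_j(S\cup\mu)\le M_j(S)$.

In particular $(-1)^jK*g\le M_j\,K*F$ on $I_j$. By (4.2), $M_j(\emptyset)\le pM_j$. Thus
$$M_j(S)\le pM_j\ \text{ for all }S,\qquad M_j(S)\ge M_j\ \text{ for }S\subset\Lambda.\tag{4.3}$$

**Step 2: a double zero forces a height to vanish.** Let $y=G_\mu\varphi$ with $\mu<\infty$, where both functions are $L$-alternating. Suppose that $y$ has a double zero at $s\in[z_j(\varphi),z_{j+1}(\varphi)]$. Then
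$$y(t)=-\mu\int_s^t\sinh(\mu(t-r))\,\varphi(r)\,dr,\tag{4.4}$$
so $(-1)^jy\le0$ on that interval. On the two remaining pieces of $I_j$ we have $(-1)^j\varphi\le0$, and $(-1)^jy\le0$ at their endpoints. So $(-1)^jy\le0$ on all of $I_j$.

Suppose now that $M_j=0$ for some $j$. By (4.3), $-(-1)^jG_ag$ is a nonnegative supersolution on $I_j$. It vanishes at $jL$, hence on all of $I_j$. So $G_ag$ has double zeros at $(j\pm1)L$, and the previous paragraph with (4.3) gives $M_{j\pm1}=0$. By induction $g\equiv0$, a contradiction.

Therefore all $M_j$ are positive, and $g_S$ has no double zero when $\emptyset\ne S\subset\Lambda$.

**Step 3: the shape of $y=g_\Lambda$.** The zeros of $y$ are exactly the points $z_j=z_j(y)$, and they are simple. We claim that for $\mu\in\Lambda$ and $x\in(z_j,z_{j+1})$,
$$\begin{aligned}(-1)^j(\mu y+y')(x)>0&\ \Longrightarrow\ (-1)^j(\mu y+y')>0\text{ on }[z_j,x],\\(-1)^j(\mu y-y')(x)>0&\ \Longrightarrow\ (-1)^j(\mu y-y')>0\text{ on }[x,z_{j+1}].\end{aligned}\tag{4.5}$$
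Take $j=0$. The function $e^{-\mu t}(\mu y+y')$ is positive at $z_0$ and negative at $z_1$. Its derivative $-\mu^2e^{-\mu t}g_{\Lambda\setminus\mu}$ has the weak pattern $+,-,+$. So it is positive exactly on an initial subinterval of $[z_0,z_1]$. The second claim follows by reflection.

**Step 4: signs at the peaks.** Let $x_j\in(z_j,z_{j+1})$ be a point where $M_j$ is attained. From now on let $\mu=a_1$ and $D_\pm=1\pm\partial/\mu$. Note that $D_\pm G_\mu$ is convolution with a probability density. We claim that
$$(-1)^jD_\pm G_\nu y\,(x_j)>0\qquad\text{for all }\nu\in\mathcal N.\tag{4.6}$$
By symmetry it suffices to treat $j=0$ and $D_+$. Write $x=x_0$ and $M=M_0$. The function $y-MF_\Lambda$ has a local maximum $0$ at $x$. Hence, with $y_1=g_{\Lambda\setminus a}=y-y''/a^2$,
$$D_+y(x)=M\,D_+F_\Lambda(x)>0,\qquad y_1(x)\ge MF_{\Lambda\setminus a}(x)>0.$$
This proves (4.6) for $\nu=\infty$.

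For finite $\nu$, let $S=(\Lambda\setminus a)\cup\nu$ and $Z=g_S=G_\nu y_1$. We first show that
$$D_+Z(x)\le pM\,D_+F_S(x).\tag{4.7}$$
The right side is positive. Let $\zeta=z_1(Z)\in[0,L]$, so that $Z(\zeta)=0$ and $Z'(\zeta)\le0$.

*Case $x\le\zeta$.* Put $E=pMF_S-Z$. By (4.3), on $I_0$ we have
$$(e^{-\mu t}D_+E)'=-\mu e^{-\mu t}\,(pMF_{S\setminus\mu}-g_{S\setminus\mu})\le0.$$
Since $D_+E(\zeta)\ge0$, it follows that $D_+E(x)\ge0$.

*Case $x>\zeta$.* Then $[\zeta,x]\subset[0,L]$. Since $y_1(x)>0$, we have $Z\le0\le y_1$ on $[\zeta,x]$. So $Z''=\nu^2(Z-y_1)\le0$ there, and $D_+Z(x)\le0$.

This proves (4.7). Now $\varrho=D_+F_{\Lambda\setminus a}$ is an average of translates of $F$, so $|\varrho'|\le b\varrho$. By (4.1), (4.7) and Lemma 4.1, at the point $x$,
$$(\nu^2-a^2)D_+G_\nu y=\nu^2D_+y-a^2D_+Z\ge M\,(\nu^2G_a\varrho-pa^2G_\nu\varrho)>0.$$
This proves (4.6).

Adding the two inequalities in (4.6) shows that $M_j(\Lambda\cup\nu)>0$. By Steps 1 and 2, no $g_S$ with $S\ne\emptyset$ has a double zero.

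**Step 5: the mixture.** It remains to show that $K*g=g/V$ has no double zero. It suffices to work on $[x_0,x_1]$. Put $z=z_1(y)$ and $Y=G_\nu y$. We claim that
$$D_-Y>0\text{ on }[x_0,z],\qquad D_+Y<0\text{ on }[z,x_1].\tag{4.8}$$
For $\nu=\infty$ this follows from (4.5) and (4.6).

Let $\nu$ be finite. Since $\nu>\mu$, (4.6) gives $(\nu Y-Y')(x_0)>0$ and $(\nu Y+Y')(x_1)<0$. Moreover,
$$\bigl(e^{\nu t}(\nu Y-Y')\bigr)'=\nu^2e^{\nu t}y,\qquad\bigl(e^{-\nu t}(\nu Y+Y')\bigr)'=-\nu^2e^{-\nu t}y.$$
So both inequalities persist at $z$, that is, $Y'(z)<-\nu|Y(z)|$. Hence (4.8) holds at the endpoints of the two intervals. The maximum principle for $(1-\nu^{-2}\partial^2)D_\pm Y=D_\pm y$ gives it inside.

Integrating (4.8) against $\omega$, we find that $D_-(K*g)$ or $D_+(K*g)$ is nonzero at each point of $[x_0,x_1]$. ∎

The hypothesis (4.2) holds for differences of solutions. If $v,\tilde v$ are positive solutions of (1.2), put
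$$g=\tilde v^p-v^p,\qquad F=\tilde v^p+v^p,\qquad V=p\int_0^1(s\tilde v+(1-s)v)^{p-1}ds.\tag{4.9}$$
Then $g=V\cdot(K*g)$, and $|F'|\le bF$ by (2.3). Writing $\tilde v/v=e^{2r}$, we find $V\cdot(K*F)/F=\tanh(pr)/\tanh r\le p$.

## 5. Classification for $\gamma\ge2$

We first compare an arbitrary solution with the bubble.

**Lemma 5.1.** *If $v\in\mathcal S$, then $B-v$ has exactly two zeros. They are simple, and $B>v$ between them.*

*Proof.* We show that $v/B$ is a strictly convex function of $x=\tanh t$. Define
$$\mathcal A_\alpha\varphi=(\cosh t)^{-\alpha-2}\,\partial_x^2\bigl((\cosh t)^\alpha\varphi\bigr).$$
A direct computation gives, with $\partial=\partial_t$,
$$4\mathcal A_\alpha=e^{2t}(\alpha+\partial)(\alpha+2+\partial)+e^{-2t}(\alpha-\partial)(\alpha+2-\partial)+2(\partial^2-\alpha^2).\tag{5.1}$$
From (2.1),
$$\begin{aligned}(a+z)\hat K(z)&=(b+z)\hat K_1(z+1),\\(a+z)(a+2+z)\hat K(z)&=(b+z)(b+2+z)\hat K_2(z+2),\\(z^2-a^2)\hat K(z)&=(z^2-b^2)\hat K_2(z).\end{aligned}$$
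Put $A=\mathcal A_av$ and $V=pv^{p-1}$. The last two identities give $A=K_2*\mathcal A_b(v^p)$. By the chain rule, $\mathcal A_b(v^p)\ge VA$, with strict inequality where $(v/B)'\ne0$. Therefore
$$A>K_2*(VA).\tag{5.2}$$

By (2.2) and $m\ge2$, the first two terms of (5.1) with $\alpha=a$ are nonnegative on $v$. So the negative part $A_-$ is bounded. As in [Kö], we use the barrier
$$\psi=e^t(av+v')+e^{-t}(av-v').$$
The first identity gives $\psi=K_1*(V\psi)$. By (2.2) and $\inf v>0$, we have $\psi\ge ce^{|t|}$. If $A_-\not\equiv0$, then $A_-/\psi$ attains a maximum $c_0>0$. But
$$A_-\le K_2*(VA_-)<c_0\,K_1*(V\psi)=c_0\psi,$$
a contradiction. So $A\ge0$, and $A>0$ by (5.2).

The function $v/B$ tends to $\infty$ at both ends. Its minimum $c$ satisfies $c>c^p$, because $v=K*v^p>c^pB$. Hence $c<1$, and the lemma follows. ∎

For $v\in\mathcal S$ and $f=v^p$, let $\mathcal C_S(v)$ be the closure of the plane curve $(f_S,f_S')$.

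For a normalized wave $\tilde v$ and $\tilde f=\tilde v^p$, every $\tilde f_S$ satisfies (2.4). So its phase curve bounds the open region
$$\mathcal D_S(\tilde v)=\{(\tilde f_S(t),q):\ 0<t<L,\ |q|<|\tilde f_S'(t)|\}.$$
Translates of $\tilde v$ are assigned the same regions. Define $\mathcal D_S(B)$ in the same way, with $L=\infty$. Write
$$v\prec\tilde v\ \text{ if }\ \mathcal C_S(v)\subset\mathcal D_S(\tilde v)\text{ for all }S,\qquad v\preceq\tilde v\ \text{ if }\ \mathcal C_S(v)\subset\overline{\mathcal D_S(\tilde v)}\text{ for all }S.$$
The curves depend continuously on $S$, since $\|G_\nu\varphi-\varphi\|_\infty\le\|\varphi'\|_\infty/\nu$. As the set of levels is compact, $v\prec\tilde v$ is an open condition on the wave $\tilde v$. The condition $v\preceq\tilde v$ is closed.

If $v\preceq\tilde v$ and $\tilde v$ is normalized, then
$$\tilde f_S-f_S\ \text{ is $L$-alternating for every }S.\tag{5.3}$$
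Indeed, $f_S=\tilde f_S\circ\vartheta$ for a $1$-Lipschitz map $\vartheta:\mathbb R\to[0,L]$. On $[0,L]$ the difference has the sign of the nonincreasing function $\vartheta(t)-t$. The other half-periods are treated in the same way.

**Lemma 5.2.** *If $v\in\mathcal S$, then $v\prec\tilde v$ for every wave $\tilde v$ of sufficiently long period.*

*Proof.* Use (4.9) with $\tilde v=B$. Every $g_S$ is negative near $\pm\infty$.

We show that every $g_S$ is positive somewhere. By Lemma 5.1, $K*g$ is positive somewhere, so $M=\max g_\Lambda/F_\Lambda>0$. Then $K*g\le M\,K*F$, so $g\le pMF$ on $\mathbb R$. At a point where $M$ is attained, (4.1) and Lemma 4.1 with $\varrho=F_{\Lambda\setminus a}$ give $g_{\Lambda\cup\nu}>0$. Since $g_{\Lambda\cup\nu}$ is an average of translates of $g_S$, the claim follows.

Next, each $g_S$ has exactly two zeros, both simple. For $S=\emptyset$ this is Lemma 5.1. Suppose it holds for $\varphi=g_S$, and let $y=g_{S\cup\mu}=G_\mu\varphi$.

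- If $y$ had a double zero in the interval $\{\varphi\ge0\}$, then (4.4) and the maximum principle would give $y\le0$ everywhere.
- If $y$ had a double zero elsewhere, then (4.4) would give $y\ge0$ on a half-line.

So the zeros of $y$ are simple. Each bounded nodal interval of $y$ contains a point where $\varphi$ has the same strict sign. Hence $\{y>0\}$ is a single interval, which completes the induction.

This argument applies to all translates of $v$ and to their limits. So the connected set $\mathcal C_S(v)$ does not meet $\partial\mathcal D_S(B)$. It contains the point $(\inf f_S,0)$, which lies in $\mathcal D_S(B)$. Thus $\mathcal C_S(v)\subset\mathcal D_S(B)$ for all $S$. The lemma follows from Proposition 3.1 and compactness. ∎

**Lemma 5.3.** *Let $v\in\mathcal S$ and let $\tilde v$ be a wave. If $v\preceq\tilde v$, then either $v\prec\tilde v$ or $v$ is a translate of $\tilde v$.*

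*Proof.* Normalize $\tilde v$, and suppose that some $\mathcal C_S(v)$ meets $\partial\mathcal D_S(\tilde v)$. Then there is a limit $v_\infty=\lim v(\cdot+s_i)$ such that $(\tilde f-v_\infty^p)_S$ has a double zero. Since $v_\infty\preceq\tilde v$, (5.3) and Theorem 4.2 give $v_\infty=\tilde v$. In particular $\mathcal H(v)=\mathcal H(\tilde v)$.

Suppose that $v$ is not a translate of $\tilde v$. After changing $s_i$ by $o(1)$, we may assume $f_\Lambda'(s_i)=0$. Apply Theorem 4.2 and its proof to $g=\tilde f-f(\cdot+s_i)$. The constants below do not depend on $i$.

The function $y=g_\Lambda$ has $y'(0)=0$. So $\delta_i:=y(0)>0$, and $\delta_i\to0$. By (4.5), $y\le e^{aL}\delta_i$ on $I_0$. By (4.3), it follows that for all $S$,
$$g_S\le C\delta_i\text{ on }[-L,L],\qquad g_S(0)\ge0.$$
Put $X_j=G_{a_j}g$. Then $C\delta_i-X_j$ is a nonnegative supersolution of $a_j^2-\partial^2$ on $[-L,L]$. Comparison with $\sinh (a_j(L-|t|))$ gives $|X_j'(0)|\le Ca_j\delta_i$. By the second form of (2.2),
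$$J(g,g)=\tfrac12\sum_j\kappa_j\bigl(X_j(0)^2-a_j^{-2}X_j'(0)^2\bigr)=O(\delta_i^2).$$
Also $\tilde v(0)-v(s_i)=(K*g)(0)=O(\delta_i)$. So (2.5) gives
$$0=\mathcal H(\tilde v)-\mathcal H(v(\cdot+s_i))=\Omega_0(g,\tilde f')+O(\delta_i^2).\tag{5.4}$$

To compute $\Omega_0$, write $\Omega^P$ for the form $\Omega$ built from an even kernel $P$. Then
$$\Omega^{P*Q}(g,h)=\Omega^P(g,Q*h)+\Omega^Q(P*g,h),$$
$$\Omega^{G_\mu}(g,h)=\mu^{-2}\bigl[G_\mu g\,(G_\mu h)'-(G_\mu g)'\,G_\mu h\bigr].$$
For compactly supported $g,h$, these identities follow by differentiating in $t$. The general case follows by approximation.

Let $(\mu_0,\dots,\mu_m)=(a_0,\dots,a_{m-1},\nu)$. Since $\tilde f_S'(0)=0$, $\tilde f_S''(0)<0$ and $g_S(0)\ge0$ for all $S$, we obtain
$$\Omega_0(g,\tilde f')=k\int\sum_{j=0}^m\mu_j^{-2}\,g_{\{\mu_0,\dots,\mu_j\}}(0)\,\tilde f''_{\{\mu_j,\dots,\mu_m\}}(0)\,d\omega(\nu)\le-c\,g_\Lambda(0).\tag{5.5}$$
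Here $c>0$ depends only on $\tilde v$. For large $i$ this contradicts (5.4). ∎

**Proof of Theorem 1(a),(b) for $\gamma\ge2$.** Let $v\in\mathcal S$ be nonconstant, and let $U(v)$ be the set of waves $\tilde v\in\mathcal F$ with $v\prec\tilde v$. This set is open, and it is nonempty by Lemma 5.2. Its closure does not contain the constant solution, because $v$ has positive oscillation.

Since $\mathcal F$ is connected, $U(v)$ has a boundary point. By Lemma 5.3, every boundary point is a translate of $v$. So $v$ is a translate of a wave in $\mathcal F$.

Now let $v_1,v_2$ be waves that are not translates of each other. The set $U(v_1)\cap U(v_2)$ likewise has a boundary point $\tilde v$. Say $\tilde v\notin U(v_1)$. By Lemma 5.3, $\tilde v$ is a translate of $v_1$. Applying the lemma to $v_2$ gives
$$v_2\prec v_1,\qquad\text{and hence}\qquad\min v_2>\min v_1.\tag{5.6}$$
So a wave is determined up to translation by its minimum. Existence follows from Proposition 3.1. ∎

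## 6. Classification for $1<\gamma<2$

We use the multiplier $e^{-nt}\partial_t$, in the spirit of Popov's frequency criterion and of the monotonicity formula in [FLS]. The two-dimensionality below is the analogue of the linear theorem of [JLX1].

Put $\Theta=1/\hat K$ and $\lambda=n/2$. Then $a<\lambda<\min(b,a+2)$. On the strip $|\operatorname{Re}z|\le\lambda$ we have $\Theta(z)=(a^2-z^2)\Theta_1(z)$, where $\Theta_1$ is holomorphic and $|\Theta_1|\asymp(1+|z|)^{2\gamma-2}$.

**Lemma 6.1.** *For $z=\lambda+i\xi$ with $\xi\in\mathbb R$, we have $q(\xi):=-\operatorname{Re}(\bar z\,\Theta(z))>0$.*

*Proof.* By symmetry let $\xi=2y\ge0$. Put $\beta=\gamma/2\in(\frac12,1)$. Then
$$-\frac{\Theta(z)}z=2^{2\gamma-1}\,\frac{\beta+iy}{\beta+\frac a2+iy}\cdot\frac{\Gamma(a+3\beta+iy)}{\Gamma(a+\beta+iy)}\cdot\frac{\Gamma(\beta-iy)}{\Gamma(1-\beta-iy)}.$$
For $x>0$ let
$$\theta(x)=\arctan\frac yx,\qquad\sigma(x)=\partial_x\arg\Gamma(x+iy)=\sum_{j\ge0}\frac y{(x+j)^2+y^2}.$$
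Both are nonnegative and nonincreasing, and $\int_x^{x+1}\sigma=\theta(x)$. An argument of $-\Theta(z)/z$ is
$$\theta(\beta)-\theta(\beta+\tfrac a2)+\theta(a+\beta)+\int_{a+\beta+1}^{a+3\beta}\sigma-\int_{1-\beta}^\beta\sigma.$$
Both intervals have length $2\beta-1<1$, and the first lies to the right of the second. So this number is at most $\theta(\beta)<\pi/2$. It is at least $-\theta(1-\beta)>-\pi/2$. ∎

The operator $\Theta(\partial)$ acts on $e^{\pm\lambda t}H^s$ through the multipliers $\Theta(\pm\lambda+i\xi)$. By Cauchy's theorem the two definitions agree on the intersection. So $\Theta(\partial)$ acts on
$$\mathcal X^s=e^{\lambda t}H^s+e^{-\lambda t}H^s.$$
Since $\Theta_1(\partial)$ is invertible between these spaces, the kernel of $\Theta(\partial)$ is spanned by $e^{\pm at}$. It follows that, for $w$ and $\varphi$ of polynomial growth, $w=K*\varphi$ holds exactly when $w\in\mathcal X^{2\gamma}$ and $\Theta(\partial)w=\varphi$.

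**Proposition 6.2.** *Let $V\ge0$ be bounded and $C^1$, with $|V'|\le nV$. Put $\mathcal L=\Theta(\partial)-V$.*

*(i) The maps $\mathcal L:e^{\pm\lambda t}H^{2\gamma}\to e^{\pm\lambda t}L^2$ have bounded inverses $\mathcal G_\pm$.*

*(ii) Let $E$ be the kernel of $\mathcal L$ in $\mathcal X^{2\gamma}$. Then $w\mapsto(w(0),w'(0))$ is an isomorphism from $E$ to $\mathbb R^2$.*

*Proof.* For real $w=e^{\lambda t}y$, Plancherel's theorem and integration by parts give
$$-\int e^{-2\lambda t}w'\,\mathcal Lw=\int q|\hat y|^2+\int\bigl(\lambda V-\tfrac12V'\bigr)y^2\ge\int q|\hat y|^2,\tag{6.1}$$
where $\hat y$ is the unitary Fourier transform. Put $N=\|e^{-\lambda t}\mathcal Lw\|_2$. Splitting the frequencies at $|\xi|=R$, we get
$$\|y\|_2^2\le C_RN\|y\|_{H^1}+R^{-2}\|y\|_{H^1}^2.$$
Also $\|y\|_{H^{2\gamma}}\le C(N+\|y\|_2)$. Hence $\|y\|_{H^{2\gamma}}\le CN$. The estimate is uniform for the potentials $sV$, $0\le s\le1$. The method of continuity and reflection give (i).

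Consequently $\Theta(\partial)-sV:\mathcal X^{2\gamma}\to\mathcal X^0$ is surjective for all $s\in[0,1]$. The dimension of its kernel is then independent of $s$, so $\dim E=2$.

Let $\delta$ be the Dirac mass at $0$. Since $\gamma>1$, we have $\delta\in H^{1/2-\gamma}$. Inverting $\Theta(\partial)$ in the corresponding weighted space, define
$$\mathcal G_\pm\delta=(1+\mathcal G_\pm V)\Theta(\partial)^{-1}\delta\in e^{\pm\lambda t}H^{\gamma+1/2}\subset C^1.$$
By density, (6.1) holds for $y\in H^{\gamma+1/2}$. It gives $(\mathcal G_+\delta)'(0)<0$. By reflection, $(\mathcal G_-\delta)'(0)>0$.

The functions $Z_\varphi=\mathcal G_+\varphi-\mathcal G_-\varphi$ lie in $E$, both for $\varphi=\delta$ and for $\varphi\in C_c^\infty$. Since $\Theta$ is even, $\mathcal G_-$ is the transpose of $\mathcal G_+$. Therefore
$$Z_\delta(0)=0,\qquad Z_\delta'(0)<0,\qquad Z_\varphi(0)=-\int\varphi\,Z_\delta.$$
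The last number is nonzero for some $\varphi\in C_c^\infty$. So the map in (ii) is onto, hence bijective. ∎

**Proof of Theorem 1(a),(b) for $1<\gamma<2$.** The difference $w$ of two positive solutions satisfies $w=K*(Vw)$, with $V$ as in (4.9). By (2.3), $|V'|\le2\gamma V$. By Proposition 6.2, a solution is therefore determined by its value and derivative at one point. As in [FK], it is then even about each of its critical points. With Proposition 3.1, this proves (a).

Let $v\in\mathcal S$ and $\varepsilon=\inf v$. If $\varepsilon\ge v_*$, then $\psi=v-v_*\ge0$ solves $\psi=K*(V\psi)$ with $V\ge V_*$. Lemma 2.1(ii) forces $\psi\equiv0$.

If $\varepsilon<v_*$, some limit of translates of $v$ attains the minimum $\varepsilon$. By (a), this limit is a wave. Hence $v$ has at least two critical points. Being even about both, $v$ is periodic, so it is a translate of that wave. ∎

**Proof of Theorem 1(c), for all $\gamma>1$.** By Proposition 3.1, the map $v\mapsto\min v$ from $\mathcal F$ to $(0,v_*]$ is continuous and proper. By (a), its fibres consist of translates. This gives continuity. By (2.3), $\varepsilon\ge v_*e^{-aL_\varepsilon}$, so $L_\varepsilon\to\infty$ as $\varepsilon\to0$. Now apply Proposition 3.1. ∎

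## 7. Isolated singularities

We pass from the classification to asymptotics by a blow-up argument with Jacobi fields, following the scheme of [KMPS, JLX1].

Fix a normalized wave $\tilde v$ of period $T=2L$. Put $\tilde f=\tilde v^p$ and $V=p\tilde v^{p-1}$. Define
$$\|w\|_s=\sup_{|t-s|\le T}|w(t)|,\qquad d_v(s)=\min_\tau\|v-\tilde v(\cdot+\tau)\|_s.$$
Let $\mathcal J$ be the space of solutions of $w=K*(Vw)$ that grow at most linearly and satisfy
$$\sup_s\,\inf_c\,\|w-c\tilde v'\|_s<\infty.$$
By (2.5), $\mathcal E(w)=\Omega_t(Vw,\tilde f')$ does not depend on $t$. It is the derivative of $\mathcal H$ at $\tilde v$ in the direction $w$, and $\mathcal E(\tilde v')=0$.

**Lemma 7.1.** *Let $v_i$ be continuous functions on $\mathbb R$, lying between two fixed positive constants. Suppose that:*

- *$0<d_i:=d_{v_i}(0)\to0$;*
- *$d_{v_i}(s)\le e^{|s|/i}d_i$ for all $s$;*
- *$v_i-K*v_i^p=o(d_i)$ locally uniformly.*

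*Then there are $\tau_i\in[0,T]$ such that, along a subsequence,*
$$\frac{v_i(\cdot-\tau_i)-\tilde v}{d_i}\to w\in\mathcal J\setminus\mathbb R\tilde v',\qquad\frac{\mathcal H(v_i(\cdot-\tau_i))-\mathcal H(\tilde v)}{d_i}\to\mathcal E(w).$$

*Proof.* Since $\tilde v$ is a wave, on any interval of length $T$ we have
$$\sup|\tilde v(\cdot+\tau)-\tilde v(\cdot+\tau')|\asymp\operatorname{dist}(\tau-\tau',T\mathbb Z).\tag{7.1}$$
So the optimal phases for $d_{v_i}(jT)$ and $d_{v_i}((j+1)T)$ differ by $O(e^{|j|T/i}d_i)$ modulo $T$.

Let $\tau_i$ be the optimal phase at $s=0$, and let $w_i$ be the first quotient in the statement. Then $|w_i|\le C(1+|t|)e^{|t|/i}$. Moreover $w_i=K*(V_iw_i)+o(1)$, where $V_i\to V$ boundedly and locally uniformly. Since $|K'|\le aK$, a subsequence converges locally uniformly to a solution $w$.

The bounds on $d_{v_i}$ give $w\in\mathcal J$. By the optimality of $\tau_i$, $\inf_c\|w-c\tilde v'\|_s=1$ at $s=\lim\tau_i$. The second limit follows by dominated convergence. ∎

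**Proposition 7.2.** *If $w\in\mathcal J$ and $\mathcal E(w)=0$, then $w\in\mathbb R\tilde v'$.*

*Proof for $1<\gamma<2$.* Otherwise $w$ and $\tilde v'$ span the space $E$ of Proposition 6.2. Then $E$ consists of functions of at most linear growth, and $\mathcal E=0$ on $E$.

Let $\varphi\in C_c^\infty$ and $w_\pm=\mathcal G_\pm\varphi$. The function $w_\pm$ decays exponentially at $\mp\infty$, and $w_+-w_-\in E$. So both grow at most linearly, and $w_\pm=K*g_\pm$ with $g_\pm=Vw_\pm+\varphi$.

By (2.5), $\frac d{dt}\Omega_t(g_\pm,\tilde f')=\varphi\tilde v'$. Also $\Omega_t(g_\pm,\tilde f')\to0$ as $t\to\mp\infty$. Hence $\mathcal E(w_+-w_-)=\int\varphi\tilde v'$. This is nonzero for some $\varphi$, a contradiction.

*Proof for $\gamma\ge2$.* For $\phi\in\mathcal J$ and $g=V\phi$, define the Wronskians
$$W_S(\phi)=g_S'\tilde f_S'-g_S\tilde f_S''.$$
The vector $(\tilde f_S',\tilde f_S'')$ never vanishes. So $W_S(\phi)$ vanishes at a point exactly when $g_S+c\tilde f_S'$ has a double zero there for some $c$.

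Theorem 4.2, with $F=\tilde f$, therefore gives the following statement.

$(*)$ *Suppose that $\phi\in\mathcal J\setminus\mathbb R\tilde v'$ and that $g_S+c\tilde f_S'$ is $L$-alternating for all $S$ and $c$. Then $W_S(\phi)>0$ everywhere, for all $S$.*

The sign is read off at $t=0$. The alternation hypothesis holds whenever all $W_S(\phi)\ge0$. Indeed, in that case $(-1)^jg_S(jL)\ge0$, and $g_S/\tilde f_S'$ is nondecreasing on each open half-period.

We construct one field with positive Wronskians. Take waves $v_i$ whose minima decrease to $\min\tilde v$, translated so that $d_{v_i}$ is maximal at $0$. By (5.6), $v_i\prec\tilde v$. By Theorem 1(c), Lemma 7.1 applies. Let $-w_1$ be the resulting limit. For each $c$,
$$\frac{\tilde v-v_i(\cdot-\tau_i-cd_i)}{d_i}\to w_1+c\tilde v'.$$
By (5.3), $w_1$ satisfies the hypothesis of $(*)$. So all $W_S(w_1)>0$. In particular $(Vw_1)_S(0)>0$ for all $S$, and (5.5) gives $\mathcal E(w_1)<0$.

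Let $\Sigma$ be the set of $s\in\mathbb R$ for which all $W_S(w_1+sw)\ge0$. It is closed and contains $0$. We show that it is open.

For $\phi\in\mathcal J$ there are constants $c_j$ such that the functions $\phi(\cdot+jT)-c_j\tilde v'$ are $O(1+|t|)$, uniformly in $j$. By the equation, the same holds for their derivatives. So these functions are precompact in $C^\infty_{\rm loc}$, and $W_S(\phi)$ is bounded uniformly in $S$ and $t$.

Let $s\in\Sigma$, and suppose that $\inf_{S,t}W_S(w_1+sw)=0$. By this compactness there is $\phi\in\mathcal J$ with all $W_S(\phi)\ge0$, with some $W_S(\phi)$ vanishing at a point, and with $\mathcal E(\phi)=\mathcal E(w_1)\ne0$. This contradicts $(*)$. So the infimum is positive, and $\Sigma$ is open.

Hence $\Sigma=\mathbb R$. This forces $W_\emptyset(w)\equiv0$, so $w\in\mathbb R\tilde v'$. ∎

It follows that $\varepsilon\mapsto\mathcal H(v_\varepsilon)$ is not constant on any interval. Otherwise Lemma 7.1, applied to nearby waves as above, would contradict Proposition 7.2.

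**Proof of Theorem 2.** Suppose that $u$ is unbounded near $0$. For large $t$, let $v(t)=e^{-at}\bar u(e^{-t})$. By (1.4) and Lemma 2.2, $v$ lies between two positive constants. By (1.3) and $K'\in L^1$, it has bounded derivative. Extend $v$ to a $C^1$ function on $\mathbb R$ with the same properties.

Averaging (1.3) and using (1.4), we find $\alpha>0$ such that $v-K*v^p=O(e^{-\alpha t})$ as $t\to\infty$. By (2.6),
$$\mathcal H(v(\cdot+t))=\mathcal H_\infty+O(e^{-\alpha t})\tag{7.2}$$
for some constant $\mathcal H_\infty$.

The locally uniform limits of $v(\cdot+t)$ as $t\to\infty$ form a compact connected subset of $\mathcal S$, on which $\mathcal H=\mathcal H_\infty$. By Theorem 1 and the remark above, they are all translates of a single $v_\varepsilon$. If $\varepsilon<v_*$, let $\tilde v$ be the corresponding normalized wave and put $d=d_v$. If $\varepsilon=v_*$, put $d=|v-v_*|$. In both cases $d(t)\to0$ as $t\to\infty$.

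We claim that $d(t)=O(e^{-\eta t})$ for some $\eta>0$. If not, there are $s_i\ge i^2$ with $d(s_i)\ge e^{-s_i/i^2}$. Let $t_i$ maximize $e^{-|t-s_i|/i}d(t)$, and put $d_i=d(t_i)$. Then
$$d_i\ge d(s_i),\qquad|t_i-s_i|\le s_i/i+Ci,\qquad d(t_i+s)\le e^{|s|/i}d_i\ \text{ for all }s.$$
In particular $e^{-\alpha t_i}=o(d_i^2)$. Put $v_i=v(\cdot+t_i)$.

If $\varepsilon<v_*$, then Lemma 7.1 and (7.2) give $w\in\mathcal J\setminus\mathbb R\tilde v'$ with $\mathcal E(w)=0$. This contradicts Proposition 7.2.

If $\varepsilon=v_*$, then a subsequence of $(v_i-v_*)/d_i$ converges to a bounded solution of $w=V_*K*w$ with $|w(0)|=1$. By the Fourier transform, $w=A\cos(\xi_*t+t_0)$ with $A\ne0$. By (2.5), $2J(1,g)=(K*g)(0)$. So the linear terms in the expansion of $\mathcal H$ at $v_*$ cancel, up to an error $O(e^{-\alpha t_i})$, and
$$\frac{\mathcal H(v_i)-\mathcal H(v_*)}{d_i^2}\to V_*^2J(w,w)-\tfrac12V_*w(0)^2.$$
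By (2.5), the right side does not depend on $t_0$. Averaging over $t_0$ shows that it equals
$$\tfrac14A^2V_*^2\,\xi_*\,\frac d{d\xi}\hat K(i\xi)\Big|_{\xi=\xi_*}<0.$$
This contradicts (7.2), and the claim is proved.

When $\varepsilon<v_*$, the claim and (7.1) show that the optimal phases converge at an exponential rate. So in both cases $v(t)=v_\varepsilon(t-\tau)+O(e^{-\eta t})$ for some $\tau$. Since $v_\varepsilon$ is even, (1.4) completes the proof. ∎

## References

[ADORW] J. H. Andrade, A. DelaTorre, J. M. do Ó, J. Ratzkin, J. Wei, *Classification of fractional, singular Yamabe metrics on a twice punctured sphere I*, arXiv:2511.05225.

[AO] J. H. Andrade, J. M. do Ó, *Asymptotics for singular solutions to conformally invariant fourth order systems in the punctured ball*, preprint, 2020.

[B] F. G. Bogo, *Global classification of the flat singular Escobar–Yamabe equation*, arXiv:2611.11400.

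[CGS] L. Caffarelli, B. Gidas, J. Spruck, *Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth*, Comm. Pure Appl. Math. 42 (1989).

[CLO1] W. Chen, C. Li, B. Ou, *Qualitative properties of solutions for an integral equation*, Discrete Contin. Dyn. Syst. 12 (2005).

[CLO2] W. Chen, C. Li, B. Ou, *Classification of solutions for an integral equation*, Comm. Pure Appl. Math. 59 (2006).

[DDGW] A. DelaTorre, M. del Pino, M. d. M. González, J. Wei, *Delaunay-type singular solutions for the fractional Yamabe problem*, Math. Ann. 369 (2017).

[FK] R. L. Frank, T. König, *Classification of positive singular solutions to a nonlinear biharmonic equation with critical exponent*, Anal. PDE 12 (2019).

[FLS] R. L. Frank, E. Lenzmann, L. Silvestre, *Uniqueness of radial solutions for the fractional Laplacian*, Comm. Pure Appl. Math. 69 (2016).

[GMS] M. d. M. González, R. Mazzeo, Y. Sire, *Singular solutions of fractional order conformal Laplacians*, J. Geom. Anal. 22 (2012); arXiv:0911.1030.

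[JLX1] T. Jin, Y. Liao, J. Xiong, *Classification and asymptotics for the boundary Yamabe equation with an isolated singularity*, arXiv:2611.07636.

[JLX2] T. Jin, Y. Liao, J. Xiong, sequel to [JLX1] treating $0<\gamma<1$, preprint, 2026 (as reported in [JLX1] and [Kö]).

[JX] T. Jin, J. Xiong, *Asymptotic symmetry and local behavior of solutions of higher order conformally invariant equations with isolated singularities*, Ann. Inst. H. Poincaré C 38 (2021); arXiv:1901.01678.

[Ki] H. Kielhöfer, *Bifurcation Theory*, 2nd ed., Springer, 2012.

[KMPS] N. Korevaar, R. Mazzeo, F. Pacard, R. Schoen, *Refined asymptotics for constant scalar curvature metrics with isolated singularities*, Invent. Math. 135 (1999).

[Ko] A. N. Kolmogorov, *On inequalities between upper bounds of consecutive derivatives of an arbitrary function defined on an infinite interval*, Uchen. Zap. Moskov. Gos. Univ. Mat. 30 (1939).

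[Kö] T. König, *Classification and non-degeneracy of Delaunay-type solutions to the polyharmonic Yamabe equation*, arXiv:2612.02331.

[Li] Y. Y. Li, *Remark on some conformally invariant integral equations: the method of moving spheres*, J. Eur. Math. Soc. 6 (2004).

[R] J. Ratzkin, *On constant Q-curvature metrics with isolated singularities*, preprint, 2020.

[Ra] P. H. Rabinowitz, *Some global results for nonlinear eigenvalue problems*, J. Funct. Anal. 7 (1971).
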